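\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{que}[equation]{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\A}{\mathcal A}
\newcommand{\U}{\mathcal U}
\newcommand{\HH}{\mathcal H}
\newcommand{\I}{\mathcal I}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ga}{\Gamma}
\newcommand{\hs}{\mathfrak h}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\out}{\operatorname{Out}}

\begin{document}

\title{Virtual specialness of cocompactly cubulated groups}
\author{Claude}
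\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a uniform lattice in the automorphism group of a locally finite $CAT(0)$ cube complex $X$. We show $G$ is virtually special if and only if the common stabilizer of two hyperplanes acts on the projection of one to the other with a number of orbits which is bounded independently of the pair. We assume neither relative hyperbolicity nor a hierarchy. It follows that when $X$ has a factor system, the only obstruction to virtual specialness is an irreducible lattice in a convex product subcomplex. As an application, we characterize the groups commensurable to a right-angled Artin group with finite outer automorphism group among the groups quasi-isometric to it. The proof reduces to Agol's theorem through a finite sequence of Dehn fillings, each of which is again cocompactly cubulated.

\smallskip
\noindent\textbf{AMS classification numbers}. 20F65, 20F67, 20F69
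\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and overview}
Agol proved that every geometric action of a hyperbolic group on a $CAT(0)$ cube complex is virtually special \cite{Agol}, building on work of Haglund and Wise \cite{HW,HW2,Wise}. The statement fails without hyperbolicity, because of the irreducible lattices in products of trees found by Wise \cite{WiseThesis} and Burger--Mozes \cite{BM}. This leaves the following question.

\begin{que}\label{question}
Which geometric actions on $CAT(0)$ cube complexes are virtually special? To what extent are irreducible lattices in products the only obstruction?
\end{que}

Our starting point is Huang's study \cite{Huang} of groups quasi-isometric to a right-angled Artin group (RAAG) $G(\Ga)$ with $\out(G(\Ga))$ finite. Such a group is cocompactly cubulated \cite{HK}, and the main difficulty in showing that it is commensurable to $G(\Ga)$ is to prove virtual specialness. Huang does this when $\Ga$ is star-rigid and has no induced 4-cycle, although these groups are usually not relatively hyperbolic. When $\Ga$ has an induced 4-cycle, he builds counterexamples out of irreducible lattices.

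The other general results on Question \ref{question} which we know are of two kinds.
\begin{itemize}
\item The group is hyperbolic relative to subgroups which act virtually specially on convex cores. This case is due to Groves--Manning \cite{GM2} and Oreg\'on-Reyes \cite{OR}.
\item The quotient complex comes with a splitting. Huang and Wise \cite{HuW} treat graphs of cube complexes with hyperbolic vertex groups and finite stature. See also \cite{Li1,Li2}.
\end{itemize}
In this paper we give a necessary and sufficient condition which applies to every cocompact cubulation.

\subsection{Main results}
Let $X$ be a locally finite $CAT(0)$ cube complex and let $G\le\aut(X)$ be a \emph{uniform lattice}, i.e.\ $G$ acts properly and cocompactly. We say $G$ is \emph{virtually special} if a finite index subgroup acts freely on $X$ with special quotient. For hyperplanes $h$ and $h'$, let $G_h$ and $G_{h'}$ be their stabilizers, and let $\pi_h(h')$ be the nearest point projection of the carrier of $h'$ to the carrier of $h$. The group $G_h\cap G_{h'}$ always acts cocompactly on $\pi_h(h')$.

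\begin{definition}
$G$ has \emph{bounded holonomy} if there is a number $b$ such that for every pair of hyperplanes $h,h'$, the group $G_h\cap G_{h'}$ has at most $b$ orbits of vertices in $\pi_h(h')$.
\end{definition}

Informally, a flat strip between two hyperplanes closes up in $X/G$ after a length which does not depend on its width. This is automatic when $X$ is hyperbolic, since wide strips are short. The notion is related to, but different from, the trivial holonomy of \cite{Huang}.

\begin{thm}\label{main}
A uniform lattice $G\le\aut(X)$ is virtually special if and only if it has bounded holonomy.
\end{thm}

Unlike the separability criterion of \cite[Theorem 9.19]{HW}, the condition does not mention finite quotients of $G$. Nevertheless it implies that $G$ is residually finite and linear over $\Z$.

Let $A\times B\subset X$ be a convex subcomplex with both factors unbounded, and let $H\le G$ be the subgroup preserving it together with each factor. Suppose $H$ acts cocompactly on $A\times B$. The product is \emph{reducible} if the kernel of $H\to\aut(B)$ is cocompact on $A$ and the kernel of $H\to\aut(A)$ is cocompact on $B$. Otherwise it is an \emph{irreducible product} for $G$.

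Factor systems were introduced in \cite{BHS}; see Section \ref{sec_factor}. Having one is a property of $X$ alone. It holds whenever $X$ is convex in the universal cover of a compact Salvetti complex, and in many other cases \cite{HS}, but not always \cite{ShNo}.

\begin{thm}\label{factor}
Suppose $X$ has a factor system. The following are equivalent for a uniform lattice $G\le \aut(X)$.
\begin{enumerate}
\item $G$ is virtually special.
\item $G$ has no irreducible product.
\item There is $m\ge 1$ such that whenever a positive power of $g\in G$ stabilizes a hyperplane, so does $g^m$.
\end{enumerate}
\end{thm}

A virtually special lattice forces $X$ to have a factor system \cite{BHS}. So for arbitrary $X$, the lattice $G$ is virtually special exactly when $X$ has a factor system and $G$ has no irreducible product.

Together with a theorem of Shepherd \cite{ShComm}, this gives a conjugation theorem.

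\begin{cor}\label{lattice}
Let $X$ be the universal cover of the Salvetti complex of a RAAG, or the right-angled building of a finite graph product of finite groups. Let $G_0\le\aut(X)$ be that RAAG or graph product. A uniform lattice $G\le\aut(X)$ has a conjugate which shares a finite index subgroup with $G_0$ if and only if $G$ has no irreducible product.
\end{cor}

Huang asks when a group quasi-isometric to $G(\Ga)$ is commensurable to it \cite[Question 1.1]{Huang}. We answer this when $\out(G(\Ga))$ is finite, with no further condition on $\Ga$.

\begin{thm}\label{raag}
Suppose $\out(G(\Ga))$ is finite and $G(\Ga)\not\cong\Z$. Let $H$ be a finitely generated group quasi-isometric to $G(\Ga)$, and let $Y$ be the blow-up building on which $H$ acts by \cite{HK}. Then $H$ is commensurable to $G(\Ga)$ if and only if its image in $\aut(Y)$ has no irreducible product.
\end{thm}

\subsection{Sketch of proof and organization of the paper}
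Suppose $G$ has bounded holonomy.

\textit{Step 1:} The intersections of stabilizers of distant hyperplanes fall into finitely many classes. We induct on the number of infinite classes. If there are none, $X$ is hyperbolic and Agol's theorem applies. Otherwise we pick a minimal class. Its members are hyperbolic groups, and any two of them are either orthogonal or have bounded projections to each other (Section \ref{sec_structure}).

\textit{Step 2:} We kill a deep finite index subgroup of each member. The kernel $N$ satisfies a Greendlinger lemma, which allows us to lift small configurations of convex sets from $X/N$ to $X$ (Section \ref{sec_quotient}).

\textit{Step 3:} Hyperplanes need not separate $X/N$, so we join them into walls which do (Section \ref{sec_walls}). The local rule for joining them comes from a finite quotient of a right-angled Coxeter group (Lemma \ref{blocks}). This rule is what makes the action of $G/N$ on the dual cube complex proper.

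\textit{Step 4:} The new action is cocompact, has bounded holonomy and has fewer classes. So it is virtually special by induction, and we pull back a special cover (Section \ref{sec_cube}). The applications are in Section \ref{sec_applications}.

Several ideas are borrowed. Huang \cite{Huang} collapses product directions to reach a hyperbolic complex. Inductions through cubulated quotients appear in \cite{Wise,HuW,GM1}. Joining hyperplanes across relators is the basic construction of Wise's cubical small cancellation theory \cite{Wise}. Lemma \ref{chain} is a ping-pong argument in the style of \cite{CLM}. Proposition \ref{greendlinger} adapts the windmills of \cite{DGO,Dah}, though we do not need the invariant colouring used in \cite{Dah}. Lifting by lowering a complexity follows \cite{DHS,BHMS}. Finite quotients which respect all standard retractions are used, for another purpose, in \cite{ABJ}.

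\section{Preliminaries}

\subsection{$CAT(0)$ cube complexes}
Let $X$ and $G$ be as in the introduction. We identify a subcomplex with its vertex set and use the combinatorial metric $d$. Convex sets are nonempty, and $\pi_A$ is the nearest point projection to a convex set $A$. A hyperplane \emph{crosses} a set if it separates two of its vertices.

\emph{When we speak of distances to a hyperplane, of its projections, or of the sets which it meets or is separated from, the hyperplane stands for its carrier.} Two hyperplanes \emph{touch} if their carriers meet. They \emph{osculate} if they touch, are distinct and do not cross.

Two subgroups are \emph{commensurate} if their intersection has finite index in both. A subgroup is \emph{convex} if it acts cocompactly on a convex set, called a \emph{core}. We use the following standard facts, often without comment. See \cite{BHS,HS} for projections, \cite{Gen} for the grid criterion which gives (5), and \cite[Section 3]{CS} for (6).

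\begin{lem}\label{facts}
Let $A,B\subset X$ be convex.
\begin{enumerate}
\item (Helly) Finitely many pairwise intersecting convex sets have a common vertex.
\item $d(A,B)$ is the number of hyperplanes separating $A$ from $B$. The set $\pi_A(B)=\{a\in A\mid d(a,B)=d(A,B)\}$ is convex. It is crossed exactly by the hyperplanes crossing both $A$ and $B$, and it meets every convex set which meets both. For $a\in A$ and $b\in B$ we have $d(a,b)\ge d(a,\pi_A(B))+d(A,B)$.
\item If $H,H'\le G$ act cocompactly on $A,B$ respectively, then $H\cap H'$ acts cocompactly on $\pi_A(B)$. The members of a locally finite equivariant family of subsets lie in finitely many orbits and have cocompact stabilizers.
\item The convex hull of the $s$-neighbourhood of $A$ lies in the $(s\dim X)$-neighbourhood of $A$. If $d(A,B)>s\dim X$, then more than $s$ pairwise disjoint hyperplanes separate $A$ from $B$.
\item If the sets $\pi_h(h')$ with $d(h,h')$ sufficiently large have uniformly bounded diameter, then $X$ is hyperbolic.
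\item Every infinite convex subgroup has a finite index subgroup with an \emph{essential} core $F$. This means that for each hyperplane $h$ crossing $F$, both sides of $h$ contain points of $F$ arbitrarily far from $h$. The set of hyperplanes crossing $F$ is the same for commensurate subgroups.
\end{enumerate}
\end{lem}

A set $\I$ of hyperplanes determines a \emph{restriction quotient} of $X$ \cite{CS}. This is a $CAT(0)$ cube complex with hyperplane set $\I$. The quotient map takes convex sets to convex sets and carriers onto carriers, and the distance between the images of two vertices is the number of hyperplanes of $\I$ separating them.

\subsection{Special cube complexes}
We refer to \cite{HW} for special cube complexes. We use two substantial results about them.

\begin{thm}[\cite{Agol}]\label{agol}
If a hyperbolic group acts properly and cocompactly on a $CAT(0)$ cube complex, then a finite index subgroup acts freely with special quotient.
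\end{thm}

\begin{thm}[{\cite[Theorem A.1]{OR}}, see also \cite{ShProd}]\label{separable}
If $K$ acts properly, cocompactly and virtually specially on a $CAT(0)$ cube complex, then the product of two convex subgroups is closed in the profinite topology of $K$.
\end{thm}

\begin{lem}\label{pairs}
Let $K$ be as in Theorem \ref{separable}, acting on a set $\Omega$ with convex stabilizers. Let $\mathcal P\subset\Omega\times\Omega$ be a union of finitely many orbits. Then there is a finite index normal subgroup $K_0$ with the following property. If $k_1,k_2\in K_0$ and both $(\omega_1,\omega_2)$ and $(k_1\omega_1,k_2\omega_2)$ lie in $\mathcal P$, then these pairs are in the same $K$-orbit.
\end{lem}

\begin{proof}
Choose representatives for the orbits in $\mathcal P$. Suppose two distinct ones have the form $(\omega_1,\omega_2)$ and $(a_1\omega_1,a_2\omega_2)$, and let $S_i$ be the stabilizer of $\omega_i$. Then $a_1^{-1}a_2\notin S_1S_2$. Choose $K_0$ such that $a_1^{-1}a_2\notin S_1S_2K_0$ in each of these finitely many cases. An equality $(k_1\omega_1,k_2\omega_2)=g(a_1\omega_1,a_2\omega_2)$ would give $a_1^{-1}a_2\in S_1k_1^{-1}k_2S_2\subset S_1S_2K_0$.
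\end{proof}

\begin{lem}\label{necessary}
A virtually special lattice has bounded holonomy.
\end{lem}

\begin{proof}
Let $G_0\le G$ be of finite index with $X/G_0$ special. A local isometry to a Salvetti complex gives a $G_0$-invariant labelling of oriented edges, in which parallel edges have equal labels and distinct edges leaving a vertex have distinct labels. There are finitely many orbits of touching pairs of hyperplanes, so assume $d(h,h')>0$. Suppose $x,gx\in\pi_h(h')$ with $g\in G_0$. Take a geodesic which crosses $h$ to $x$, runs to $\pi_{h'}(x)$ and then crosses $h'$. It has a parallel copy through $gx$. This copy has the same labels, so it is the $g$-translate. Thus $g\in G_h\cap G_{h'}$, and the number of orbits is at most the number of vertices of $X/G_0$.
\end{proof}

\section{The structure of minimal factors}\label{sec_structure}
From now until the end of Section \ref{sec_cube}, $G$ has bounded holonomy.

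\subsection{The complexity}
For a vertex $x$ and a hyperplane $h$, let $P(x,h)$ be the set of vertices separated from $h$ by the same hyperplanes as $x$. It is convex. Let $A(x,h)$ be its stabilizer in $G_h$. By Lemma \ref{facts} (2),
\begin{equation}\label{slice}
\pi_F(h)=F\cap P(x,h)\qquad\text{if $F$ is convex and $x\in\pi_F(h)$.}
\end{equation}

\begin{lem}\label{finite}
$A(x,h)$ acts cocompactly on $P(x,h)$. For fixed $x$ there are only finitely many pairs $(P(x,h),A(x,h))$.
\end{lem}

\begin{proof}
Let $k_1,\dots,k_m$ be the hyperplanes adjacent to $x$ which separate $x$ from $h$. They pairwise cross, so $m\le\dim X$. Put $k_0=h$ and $A=\bigcap_{i=0}^mG_{k_i}$. The hyperplanes separating $x$ from $h$ are $k_1,\dots,k_m$ and those separating one of them from $h$. So $A$ preserves $P=P(x,h)$, and every vertex of $P$ is adjacent to $k_1,\dots,k_m$. Hence $\pi_h$ embeds $P$ into $\bigcap_{i=0}^m\pi_h(k_i)$, equivariantly under $A$.

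Let $s$ bound the orders of vertex stabilizers. For a vertex $o$, the set of $g\in G$ with $go\in\pi_h(k_i)$ is a union of at most $bs$ right cosets of $G_h\cap G_{k_i}$. The intersection of these sets over $i$ is a union of at most $(bs)^{m+1}$ right cosets of $A$. So $A$, and hence $A(x,h)$, has at most $n$ orbits on $P$, where $n$ is independent of $x$ and $h$.

It follows that $A(x,h)$ is generated by elements moving $x$ at most $2n+1$, and that $P$ is the orbit of its intersection with the $n$-ball about $x$. This leaves finitely many possibilities.
\end{proof}

For $r\ge1$, let $\A_r$ be the set of infinite subgroups of $G$ commensurate with some
\[G_{h_1}\cap\dots\cap G_{h_{2n}},\qquad n\ge 1,\quad d(h_{2i-1},h_{2i})\ge r\ \text{ for all } i.\]
Let $c_r$ be the number of members of $\A_r$, up to conjugation and passing to commensurate subgroups. The \emph{complexity} is $c(G,X)=\min_r c_r$. An \emph{atom} is a member $A\in\A_r$ such that for each $A'\in\A_r$, the group $A\cap A'$ is finite or of finite index in $A$.

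\begin{lem}\label{atom}
Each $c_r$ is finite. If $c_r>0$, then $\A_r$ contains an atom. If $c_r=0$, then $X$ is hyperbolic.
\end{lem}

\begin{proof}
Given $h_1,\dots,h_n$, put $F_0=X$ and $F_i=\pi_{F_{i-1}}(h_i)$. Then $\bigcap_{j\le i}G_{h_j}$ acts cocompactly on $F_i$. For $x\in F_n$, \eqref{slice} gives $F_i=\bigcap_{j\le i}P(x,h_j)$. The subgroup $\bigcap_jA(x,h_j)$ of $\bigcap_jG_{h_j}$ is also cocompact on $F_n$, so it has finite index. Now Lemma \ref{finite} shows that $c_r$ is finite.

The same lemma bounds the number of distinct sets among the $F_i$ uniformly. When $F_i=F_{i'}$ the corresponding groups are commensurate. So a member of $\A_r$ can be replaced only finitely many times by an infinite intersection of infinite index, and we reach an atom.

Finally, the sets $\pi_h(h')$ lie in finitely many orbits by \eqref{slice}. If $c_r=0$, those with $d(h,h')\ge r$ are bounded, and Lemma \ref{facts} (5) applies.
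\end{proof}

\subsection{Product regions}
Assume $c(G,X)>0$, and fix $r$ with $c_r=c(G,X)$ and an atom of $\A_r$. Let $\U$ be the set of classes of its conjugates under the relation of being commensurate. $G$ acts transitively on $\U$. We write $G_U$ for the stabilizer of $U\in\U$.

The next proposition attaches to $U$ a set $\I_U$ of hyperplanes. We write $p_U:X\to X_U$ for its restriction quotient, and $d_U$ and $\diam_U$ for distances and diameters of images in $X_U$.

\begin{prop}\label{structure}
There is a constant $C\ge1$, and an equivariant assignment to each $U\in\U$ of a convex set $M_U$, a partition $\HH_U=\I_U\sqcup\OO_U$ of the hyperplanes crossing $M_U$, and a subgroup $K_U\vartriangleleft G_U$ in the class $U$, such that the following hold.
\begin{enumerate}
\item $K_U$ preserves each side of each hyperplane in $\OO_U$. It acts properly and cocompactly on $X_U$, which is locally finite and hyperbolic.
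\item The family $\{M_U\}$ is locally finite. Every convex set disjoint from $M_U$, and every hyperplane not in $\HH_U$, has $\diam_U\le C$.
\item $d(x,h)\le d(x,M_U)+d_U(x,h)+C$ for $x\in X$ and $h\in\I_U$.
\item If $A\in\A_r$ has a core $F$ with $\diam_UF=\infty$, then $A\cap K_U$ has finite index in $K_U$.
\item Distinct $U,V\in\U$ are either \emph{transverse}, meaning that $\diam_UM_V\le C$ and $\diam_VM_U\le C$, or \emph{orthogonal}, meaning that $\I_U\subset\OO_V$, $\I_V\subset\OO_U$, $K_U\le G_V$ and $K_V\le G_U$.
\end{enumerate}
\end{prop}

\begin{proof}
Pick $A_U$ in the class $U$ with an essential core $F_U$, and let $\EE_U$ be the set of hyperplanes crossing $F_U$. Call a halfspace \emph{small} if it has bounded projection to $F_U$, i.e.\ it is crossed by finitely many members of $\EE_U$. Small halfspaces are disjoint from $F_U$. Let $M_U$ be the complement of their union.

The hyperplanes crossing $M_U$ are those with no small side. Indeed, suppose $k\notin\EE_U$ has no small side. Take a vertex beyond $k$ which is closest to $F_U$. Any halfspace containing it and missing $F_U$ contains the far side of $k$, so this vertex is in $M_U$.

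Let $\OO_U$ be the set of hyperplanes with finite $A_U$-orbit. If $k\in\OO_U$, then $F_U$ is within bounded distance of $k$, so $k\notin\EE_U$. Also $\pi_{F_U}(k)$ is invariant under a finite index subgroup of $A_U$, so it equals $F_U$ by essentiality. Thus $\OO_U\subset\HH_U$, and each member of $\OO_U$ crosses each member of $\EE_U$. Put $\I_U=\HH_U\setminus\OO_U$. Let $K_U\le G_U$ be the subgroup preserving each side of each member of $\OO_U$. The objects $M_U,\I_U,\OO_U,K_U$ depend only on $U$.

(1) By \eqref{slice}, each $\pi_{F_U}(k)$ has the form $F_U\cap P(x,k)$ with $x\in F_U$, and $A_U\cap A(x,k)$ acts on it cocompactly. By Lemma \ref{finite} there are finitely many such pairs modulo $A_U$. Hence the bounded projections $\pi_{F_U}(k)$ are uniformly bounded. Moreover a single finite index subgroup of $A_U$ stabilizes all members of $\OO_U$. It preserves their sides, since it preserves $F_U$. So we may assume $A_U\le K_U$.

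Suppose $k\in\HH_U$ is far from $F_U$. Then some hyperplane $k'$ separating $k$ from $F_U$ has $d(k,k')\ge r$. The group $A_U\cap G_k$ is infinite, and a finite index subgroup of it stabilizes $k'$. As $A_U$ is an atom, it is virtually contained in $G_k\cap G_{k'}$, so $k\in\OO_U$. Therefore all members of $\I_U$ are uniformly close to $F_U$.

Let $F'_U$ be the intersection of $M_U$ with the convex hull of a large neighbourhood of $F_U$. It is a core for $A_U$, crossed by all of $\I_U$ and by finitely many members of $\OO_U$. So $p_U:F'_U\to X_U$ is onto and changes distances by a bounded amount. It follows that $X_U$ is locally finite, that $A_U$ acts properly and cocompactly on it, and that
\begin{equation}\label{coarse}
d_U(y,z)\ \text{ and }\ d(\pi_{F_U}(y),\pi_{F_U}(z))\ \text{ differ by a bounded amount.}
\end{equation}
For $x\in M_U$ and $g\in K_U$ we have $d(x,gx)=d_U(x,gx)$. So $K_U$ acts properly on $X_U$, and $A_U$ has finite index in it.

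Let $h,h'\in\EE_U$ with $d(h,h')\ge r$. The projection of $h'$ to the carrier of $h$ in $F_U$ is bounded, since otherwise $A_U\cap G_h\cap G_{h'}$ would be infinite and $h$ would be in $\OO_U$. This projection has the form $F_U\cap P(x,h)\cap P(x,h')$, so the bound is uniform. Thus $F_U$, and hence $X_U$, is hyperbolic.

(2) If $x\in M_U$, then $K_U$ is generated by elements which move $p_U(x)$, and hence $x$, a uniformly bounded distance. So $x$ lies in finitely many $M_U$. The bounds follow from \eqref{coarse}, since small halfspaces have uniformly bounded projections.

(3) Replacing $x$ by its projection, we may assume $x\in M_U$. By (2), $G_U$ is cocompact on $M_U$. So we may assume $x\in F'_U$, if $F'_U$ was chosen large enough. Then every hyperplane separating $x$ from $h$ crosses $F'_U$, and boundedly many of these are not in $\I_U$.

(4) By \eqref{coarse}, $\pi_{F_U}(F)$ is unbounded. So $A\cap A_U$ is infinite, and $A_U$ is an atom.

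(5) If $\I_U\cap\I_V$ is infinite, then (4) applied to $F'_U$ and $F'_V$ gives $U=V$. Suppose $\I_U\cap\OO_V$ is infinite. Given $v\in\EE_V$, pick $v'\in\EE_V$ with $d(v,v')\ge r$. All of $\OO_V$ crosses $\pi_v(v')$, so (4) gives $v\in\OO_U$. Thus $K_U$ preserves each side of each member of $\EE_V$. For $g\in K_U$ the set $\I_{gV}\cap\I_V$ is then infinite, so $K_U\le G_V$. By \eqref{coarse}, $K_U$ has bounded orbits in $X_V$. Hence it has finite orbits on $\I_V$, i.e.\ $\I_V\subset\OO_U$. The same argument now applies with $U$ and $V$ exchanged, so they are orthogonal.

In the remaining case $\I_U\cap\HH_V$ and $\I_V\cap\HH_U$ are both finite, so $\diam_UM_V$ and $\diam_VM_U$ are finite. If $M_U\cap M_V=\emptyset$, they are bounded by (2). There are only finitely many orbits of other pairs.
\end{proof}

The first part of the next lemma is a form of Behrstock's inequality \cite{Beh}.

\begin{lem}\label{ineq}\
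\begin{enumerate}
\item If $U,V$ are transverse and $d_V(y,M_U)>0$, then $\diam_U(\{y\}\cup M_V)\le 2C$.
\item If $d_U(y,z)>C$, then $d(y,z)\ge d(y,M_U)+d_U(y,z)$, and for $g\in K_U$,
\[d(y,gz)-d(y,z)\le d_U(y,gz)-d_U(y,z).\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) Some member of $\I_V$ separates $y$ from $M_U$. Its side containing $y$ meets $M_V$ and has $\diam_U\le C$.

(2) No hyperplane separates both $y$ and $z$ from $M_U$. So $d(y,z)$ is the sum of $d(y,M_U)$, $d(z,M_U)$, $d_U(y,z)$ and the number of members of $\OO_U$ separating $y$ from $z$. The corresponding sum is an upper bound for $d(y,gz)$, and only its third term differs.
\end{proof}

\subsection{Chains}
\begin{definition}
A \emph{chain} is a sequence $D_0,U_1,D_1,\dots,U_n,D_n$ with $D_i$ convex and $U_i\in\U$, such that $D_{i-1}$ and $D_i$ meet $M_{U_i}$, $d_{U_i}(D_{i-1},D_i)>10C$, and one of the following holds.
\begin{enumerate}
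\item[(I)] Any two consecutive $U_i$ are transverse.
\item[(II)] $D_i=g_iD_{i-1}$ with $g_i\in K_{U_i}$ for all $i$. Whenever $U_i=U_j$ with $i<j$, some $U_m$ with $i<m<j$ is transverse to $U_i$.
\end{enumerate}
\end{definition}

\begin{lem}\label{chain}
The following hold for every chain.
\begin{enumerate}
\item Let $y\in D_m$. If $m\ge i$, then $d_{U_i}(y,D_i)\le 2C$. If $m<i$, then $d_{U_i}(y,D_{i-1})\le2C$. In particular $d_{U_i}(D_0,D_n)\ge d_{U_i}(D_{i-1},D_i)-4C$.
\item Suppose $V$ is distinct from all $U_i$ and $\diam_VD_i\le C$ for all $i$. In case (I), suppose also that $V$ is transverse to all $U_i$. Then $\diam_V(D_0\cup D_n)\le7C$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By symmetry we may assume $m\ge i$. We use descending induction on $i$. Let $j>i$ be the first index with $U_j$ not orthogonal to $U_i$, and let $j=n+1$ if there is none. The sets $D_i,\dots,D_{j-1}$ all meet $M_{U_i}$ and have the same image in $X_{U_i}$. So assume $m\ge j$. Then $U_j$ is transverse to $U_i$. By induction $d_{U_j}(y,D_j)\le2C$, and $M_{U_i}$ meets $D_{j-1}$. Thus $d_{U_j}(y,M_{U_i})>7C$. Since $M_{U_j}$ also meets $D_{j-1}$, Lemma \ref{ineq} (1) gives $d_{U_i}(y,D_{j-1})\le2C$.

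(2) Let $y\in D_0$ and $z\in D_n$. If $U_i$ is orthogonal to $V$, then $p_V(D_{i-1})=p_V(D_i)$. If $U_i$ is transverse to $V$, then $d_V(D_{i-1},D_i)\le C$. In the latter case $d_{U_i}(y,z)>C$ by (1), so one of $y,z$ has positive $d_{U_i}$-distance from $M_V$. By Lemma \ref{ineq} (1), $p_V(M_{U_i})$ lies in the $2C$-ball about $p_V(y)$ or about $p_V(z)$. So each $p_V(D_i)$ lies in the $3C$-ball about one of these points, and consecutive ones are within $C$. Hence $d_V(y,z)\le7C$.
\end{proof}

\section{Construction of the quotient}\label{sec_quotient}

\subsection{The choice of subgroups and blocks}\label{sec_choice}
Choose a convex representative $A$, with a core $F_A$, for each of the $c_r$ classes in $\A_r$. By Proposition \ref{structure} (2), $\diam_UF_A\le C$ outside finitely many $A$-orbits of $U$. Choose $E\ge C$ larger than
\begin{itemize}
\item all finite values of $\diam_UF_A$;
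\item the diameter of the convex hull of any subset of $X_U$ of diameter $\le7C+2$.
\end{itemize}
Let $\kappa$ be twice the largest number of hyperplanes within $2C$ of a vertex of $X_U$, and put
\[L=20E+\kappa.\]
For fixed $U$, the conjugates $gAg^{-1}$ with $\diam_U(gF_A)=\infty$ form finitely many $G_U$-orbits. By Proposition \ref{structure} (4), they all contain one characteristic finite index subgroup $K'_U\le K_U$.

A set of halfspaces is \emph{odd between} $y$ and $z$ if an odd number of its members contain exactly one of $y,z$. This parity is additive along paths. The \emph{hyperplanes of} a set of halfspaces are those bounding its members.

\begin{lem}\label{blocks}
There are finite index subgroups $N_U\le\dot K_U\le K'_U$, normal in $G_U$, and a $G_U$-invariant partition of the halfspaces of $X_U$ into \emph{blocks}, with the following properties. All distances are taken in $X_U$.
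\begin{enumerate}
\item A nontrivial element of $\dot K_U$ moves every vertex more than $L$. Distinct hyperplanes in a $\dot K_U$-orbit are more than $L$ apart.
\item If $g,g'\in\dot K_U$, $d(h,h')\le L$ and $d(gh,g'h')\le L$, then $(gh,g'h')=(ah,ah')$ for some $a\in K_U$.
\item The members of a block are bounded by distinct hyperplanes in one $\dot K_U$-orbit.
\item $N_U$ preserves each block, and no block is odd between $y$ and $ty$ for $t\in N_U$.
\item If $d(y,N_Uz)>\kappa$, then some block is odd between $y$ and $z$ and has no hyperplane within $2C$ of $y$ or $z$.
\end{enumerate}
\end{lem}

\begin{proof}
We first thicken $X_U$. In the poset of halfspaces, forget every inclusion between halfspaces whose hyperplanes are distinct and within $4C$. Let $B$ be the dual $CAT(0)$ cube complex. It has the same hyperplanes as $X_U$, contains $X_U$ isometrically, and carries an action of $G_U$. By Lemma \ref{facts} (1) and (4), hyperplanes which pairwise cross in $B$ are uniformly close to one vertex of $X_U$. So $K_U$ acts properly and cocompactly on $B$. For $y\in X_U$, let $S_y$ be the set of hyperplanes within $2C$ of $y$ in $X_U$. In $B$ they are adjacent to $y$ and pairwise cross, so they span a cube $B_y$ at $y$.

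By Theorem \ref{agol}, $K_U$ acts virtually specially on $X_U$. In particular it is residually finite. Apply Lemma \ref{pairs} to the pairs of hyperplanes which are within $L$ in $X_U$ or touch in $B$. Passing to a deeper subgroup, we obtain a characteristic subgroup $\dot K_U\le K_U$ of finite index, contained in $K'_U$, which satisfies (1) and (2). For the second half of (1), compare the pairs $(h,h)$ and $(h,gh)$.

Label each hyperplane by its $\dot K_U$-orbit. Let $\Delta$ be the finite graph on the labels in which two are adjacent if they have representatives crossing in $B$. By our choice, distinct hyperplanes touching in $B$ have distinct labels, and they cross exactly when their labels are adjacent. Let $W$ be the right-angled Coxeter group on $\Delta$, and let $W_T$ be the subgroup generated by a set $T$ of labels. Reading labels along paths from a base vertex $o$ defines a map $\phi:B\to W$. It is a local isometry to the Davis complex, hence a convex embedding. Put $\rho(g)=\phi(go)$. Each $g\in G_U$ induces an automorphism $\theta_g$ of $\Delta$ and of $W$, and
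\begin{equation}\label{equivariance}
\phi(gy)=\rho(g)\,\theta_g(\phi(y)).
\end{equation}
In particular $\rho$ embeds $\dot K_U$ as a convex subgroup of $W$, which is separable by Theorem \ref{separable}.

Let $Q\le W$ be the intersection of the kernels of all homomorphisms to groups of order at most $n$, where $n\ge2$. It has finite index, lies in $[W,W]$, and is preserved by every endomorphism of $W$. If $y,z$ are distinct members of a finite set of representatives for $B/\dot K_U$, then $\phi(y)\phi(z)^{-1}\notin\rho(\dot K_U)$. Choose $n$ so large that these elements are not in $Q\rho(\dot K_U)$. Put $N_U=\{t\in\dot K_U\mid\rho(t)\in Q\}$. Then for all $y,z\in B$,
\begin{equation}\label{embed}
\phi(y)\in Q\phi(z)\iff y\in N_Uz.
\end{equation}

For a label $s$, let $\sigma_s(y)=Q\phi(y)W_{\Delta\setminus\{s\}}$. This coset changes across an edge if and only if the edge has label $s$. To a halfspace whose hyperplane has label $s$, assign the pair $(s,\sigma_s(y))$, where $y$ is any vertex of the halfspace adjacent to the hyperplane in $B$. The blocks are the fibres of this assignment. By \eqref{equivariance}, the partition is $G_U$-invariant and $N_U\vartriangleleft G_U$. Checking on edges, we see that the block $(s,\sigma)$ is odd between $y$ and $z$ if and only if exactly one of $\sigma_s(y),\sigma_s(z)$ equals $\sigma$. Properties (3) and (4) follow.

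For (5), suppose every block which is odd between $y$ and $z$ has a hyperplane in $S_y\cup S_z$. Let $T$ be the set of labels of $S_y$. Suppose $s\notin T$ and $\sigma_s(y)\ne\sigma_s(z)$. The blocks $(s,\sigma_s(y))$ and $(s,\sigma_s(z))$ are both odd. So they contain the two sides of the unique member of $S_z$ labelled $s$. Let $z'\in B_z$ be obtained from $z$ by crossing these hyperplanes, for all such $s$. Then $\sigma_s(z')=\sigma_s(y)$ for every $s\notin T$.

Thus for each $s\notin T$, the image of $\phi(y)^{-1}\phi(z')$ in $W/Q$ is fixed by the retraction which kills $s$. These retractions descend to $W/Q$ by the choice of $Q$. Composing them gives $\phi(z')\in Q\phi(y)W_T=Q\phi(B_y)$. By \eqref{embed}, $z'\in N_UB_y$, so $d(y,N_Uz)\le|S_y|+|S_z|\le\kappa$.
\end{proof}

We apply the lemma to one $U$ and transport the result by $G$. Blocks are regarded as sets of halfspaces of $X$. Define
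\[N=\langle N_U\mid U\in\U\rangle\vartriangleleft G,\qquad \bar G=G/N.\]
If $U,V$ are orthogonal, then $[N_U,N_V]\le N_U\cap N_V$. This intersection acts trivially on $X_U$, so it is trivial, and $N_U$ commutes with $N_V$.

\subsection{A Greendlinger lemma}

\begin{prop}\label{greendlinger}
For each $x\in X$ there is a function $\ell_x$ from $N$ to a well-ordered set with the following property. For each nontrivial $k\in N$ there are $U\in\U$ and a nontrivial $t\in N_U$ such that
\[\ell_x(t^{-1}k)<\ell_x(k)\qquad\text{and}\qquad d_U(kx,tx)\le3E.\]
In particular $d(x,kx)>L-3E$.
\end{prop}

\begin{proof}
We construct subgroups $H_n\le N$, $H_n$-invariant convex sets $\Omega_n$ and $H_n$-invariant sets $\mathcal S_n\subset\U$ such that
\[N_U\le H_n\ \text{ for }U\in\mathcal S_n,\qquad \diam_V\Omega_n\le E\ \text{ for }V\notin\mathcal S_n.\]
Start with $H_0=1$, $\Omega_0=\{x\}$ and $\mathcal S_0=\emptyset$. Let $\mathcal T_n$ be the set of $V\notin\mathcal S_n$ such that $M_V$ meets $\Omega_n$. Put
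\[H_{n+1}=\langle H_n,\ N_V\ (V\in\mathcal T_n)\rangle,\qquad\mathcal S_{n+1}=H_{n+1}(\mathcal S_n\cup\mathcal T_n),\]
and let $\Omega_{n+1}$ be the convex hull of the $1$-neighbourhood of $H_{n+1}\Omega_n$.

As $\mathcal T_n$ is $H_n$-invariant, each $k\in H_{n+1}$ can be written as
\[k=t_1\cdots t_m\,a,\qquad t_i\in N_{V_i},\quad V_i\in\mathcal T_n,\quad a\in H_n.\]
Take $m$ minimal. Put $u_i=t_1\cdots t_i$, $D_i=u_i\Omega_n$, $U_i=u_{i-1}V_i$ and $g_i=u_iu_{i-1}^{-1}\in N_{U_i}$. We claim this is a chain of type (II) from $\Omega_n$ to $k\Omega_n$. We have $d_{V_i}(\Omega_n,t_i\Omega_n)>L-E>10C$. If the condition in (II) fails, there are $i<j$ with $U_i=U_j$ and all intermediate terms orthogonal to $U_i$. Then $g_i,\dots,g_{j-1}$ fix $U_i$. So $V_j=V_i$, and $V_{i+1},\dots,V_{j-1}$ are orthogonal to $V_i$. We can commute $t_j$ to the left and merge it with $t_i$, contradicting minimality.

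If $V\notin\mathcal S_{n+1}$, then $M_V$ is disjoint from every $H_{n+1}$-translate of $\Omega_n$. So Lemma \ref{chain} (2) gives $\diam_V(H_{n+1}\Omega_n)\le7C$, and $\diam_V\Omega_{n+1}\le E$. This completes the construction.

The sets $\Omega_n$ exhaust $X$, so $N=\bigcup H_n$. Let $\ell_x(k)=(n,m)$ in the lexicographic order, where $n\ge0$ is least with $k\in H_{n+1}$ and $m$ is as above. If $k\neq1$, then $m\ge1$. Take $U=V_1$ and $t=t_1$. Lemma \ref{chain} (1) gives $d_U(kx,t\Omega_n)\le2C$, so $d_U(kx,tx)\le2C+E$.
\end{proof}

\subsection{Lifting convex sets}

\begin{definition}
Let $H\le G$ preserve a convex set $D$. Then $D$ is \emph{$H$-full} if for each $U\in\U$, either $N_U\le H$ or $\diam_UD\le E$. It is \emph{full} if this holds for its stabilizer. A pair of convex sets $D,D'$ is \emph{reduced} if $d(D,D')\le d(D,kD')$ for all $k\in N$.
\end{definition}

Vertices, $X$ itself and the cores $F_A$ are full. Translates of full sets are full. If $D$ and $D'$ are full, so is $\pi_D(D')$, since it is parallel to a subset of $D'$. In particular nonempty intersections of full sets are full.

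\begin{lem}\label{lift}\
\begin{enumerate}
\item Let $D$ be $H$-full and let $D'$ be $H'$-full. If $k\in N$ and $D$ meets both $D'$ and $kD'$, then $k\in(H\cap N)(H'\cap N)$.
\item Let $D,D',D''$ be full, with $D,D'$ reduced. If $D''$ meets both $ND$ and $ND'$, then some $N$-translate of $D''$ meets both $D$ and $D'$, hence meets $\pi_D(D')$.
\item Let $D_0,\dots,D_m$ be full, with pairwise intersecting images in $X/N$. Then $D_0\cap k_1D_1\cap\dots\cap k_mD_m\ne\emptyset$ for some $k_i\in N$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Fix $x\in D\cap D'$ and induct on $\ell_x(k)$. If $k\neq 1$, take $U,t$ from Proposition \ref{greendlinger}. Since $d_U(x,kx)>L-3E>2E$, one of $D,kD'$ has $\diam_U>E$. So $t\in H$ or $k^{-1}tk\in H'$. In both cases $D$ meets $t^{-1}kD'$, and the conclusion for $t^{-1}k$ implies the conclusion for $k$.

(2) Fix $x\in D$. Consider triples $(D_1,D_2,k)$ in which $D_1=aD'$ for some $a\in N$ preserving $D$, $k\in N$, and $D_2$ is an $N$-translate of $D''$ meeting $D_1$ and $kD$. Such triples exist. Choose one with $\ell_x(k)$ minimal. If $k=1$, then $a^{-1}D_2$ is the required translate.

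Otherwise take $U,t$ from Proposition \ref{greendlinger}. If $N_U$ preserves one of the four sets $kD,D_2,D_1,D$, we get a smaller triple. It is $(D_1,D_2,t^{-1}k)$ in the first two cases, $(D_1,t^{-1}D_2,t^{-1}k)$ in the third, and $(t^{-1}D_1,t^{-1}D_2,t^{-1}k)$ in the fourth. So all four sets have $\diam_U\le E$. Take $y\in D$ and $z\in D_1$ with $d(y,z)=d(D,D_1)$. Then
\[d_U(z,ty)\le d_U(z,kx)+d_U(kx,tx)+d_U(tx,ty)\le7E.\]
So $d_U(y,t^{-1}z)\le 7E$, while $d_U(y,z)>L-7E>7E$. By Lemma \ref{ineq} (2), $d(y,t^{-1}z)<d(y,z)$. This is impossible, since $D,D_1$ is reduced.

(3) Intersecting sets form a reduced pair. So by (2), if two full sets intersect and a third meets both modulo $N$, then it meets their intersection modulo $N$. Translate $D_1$ to meet $D_0$, replace these two sets by their intersection, and induct on $m$.
\end{proof}

\section{The geometry of walls}\label{sec_walls}
The blocks, for all $U\in\U$, generate a $G$-invariant equivalence relation on the halfspaces of $X$. Its classes are called \emph{walls}. For a wall $w$, let $G_w$ be its stabilizer, and let $Y_w$ be the convex hull of the carriers of its hyperplanes.

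A \emph{gallery} is a sequence $h_0,U_1,h_1,\dots,U_n,h_n$ in which $h_{i-1},h_i$ are distinct members of $\I_{U_i}$ in the same $\dot K_{U_i}$-orbit, and $U_i\ne U_{i+1}$. Since $h_i\in\I_{U_i}\cap\I_{U_{i+1}}$, consecutive classes are transverse. So a gallery is a chain of type (I), with $d_{U_i}(h_{i-1},h_i)>L$.

A shortest sequence of blocks joining two distinct members of a wall $w$ gives a gallery of positive length, which we call a gallery \emph{in $w$}. By Lemma \ref{chain} (1),
\begin{equation}\label{notouch}
\text{the hyperplanes bounding distinct members of a wall do not touch.}
\end{equation}

\begin{lem}\label{full}
$Y_w$ is $G_w$-full. If $k\in N$ and $Y_w$ meets $kY_w$, then $kw=w$.
\end{lem}

\begin{proof}
Suppose $w$ has a hyperplane in $\HH_V$. Then $N_V$ preserves a member of $w$ or a block in $w$, so $N_V\le G_w$. Otherwise each hyperplane of $w$ has $\diam_V\le C$, and each class in a gallery in $w$ is transverse to $V$. By Lemma \ref{chain} (2) and the choice of $E$, we get $\diam_VY_w\le E$. The second statement is Lemma \ref{lift} (1) with $D$ a vertex and $H=1$.
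\end{proof}

Fix $R\ge1$ such that $d_U(y,N_Uz)\le R$ for all $y,z$. Then each block has a hyperplane within $R$ of each vertex of $X_U$.

\begin{lem}\label{gate}
Let $q\in X$, let $h$ be a hyperplane of $w$ closest to $q$, and let $h,U,h_1,\dots,h'$ be a gallery in $w$. Then $d_U(q,h)\le R+C$ and $d_U(q,h')>2C$.
\end{lem}

\begin{proof}
For every hyperplane $k\in\I_U$ of $w$ we have $d_U(q,h)\le d_U(q,k)+C$. This is clear if $d_U(q,h)\le C$. Otherwise Lemma \ref{ineq} (2) and Proposition \ref{structure} (3) give
\[d(q,M_U)+d_U(q,h)\le d(q,h)\le d(q,k)\le d(q,M_U)+d_U(q,k)+C.\]
The first bound follows. Taking $k=h_1$ gives $L<2d_U(q,h_1)+C$, so $d_U(q,h_1)>4C$. The second bound now follows from Lemma \ref{chain} (1).
\end{proof}

\begin{lem}\label{hull}
Each vertex of $Y_w$ is within $R_1=(R+2C)\dim X$ of a hyperplane of $w$. Hence the family $\{Y_w\}$ is locally finite.
\end{lem}

\begin{proof}
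Let $q\in Y_w$, let $h$ be a closest hyperplane of $w$, and let $k$ separate $q$ from $h$. The side of $k$ containing $q$ meets some other hyperplane $h'$ of $w$. Let $U$ be the first class of a gallery in $w$ from $h$ to $h'$. By Lemma \ref{gate}, this side of $k$ has $\diam_U>C$, so it meets $M_U$. As $h$ also meets $M_U$, the hyperplane $k$ and all hyperplanes separating it from $h$ cross $M_U$. So they separate $\pi_{M_U}(q)$ from $h$. By Proposition \ref{structure} (3) and Lemma \ref{gate}, there are at most $R+2C$ of them. Now use Lemma \ref{facts} (4).
\end{proof}

The next lemma shows that passing from hyperplanes to walls creates no new wide strips.

\begin{lem}\label{far}
There is $b'$ with the following property. If $d(Y_w,Y_{w'})>R+C$, then there are hyperplanes $h$ of $w$ and $h'$ of $w'$ such that $G_h\cap G_{h'}$ preserves $w$ and $w'$ and has at most $b'$ orbits on $P=\pi_{Y_w}(Y_{w'})$.
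\end{lem}

\begin{proof}
If $w$ has a hyperplane in $\I_U$, then $M_U$ lies in the $(R+C)$-neighbourhood of $Y_w$. So $M_U$ is disjoint from $Y_{w'}$, and $\diam_UP\le\diam_UY_{w'}\le C$.

Fix $q\in P$ and a hyperplane $h$ of $w$ closest to $q$. Let $p\in P$, and let $k$ be a hyperplane of $w$ with $d(p,k)\le R_1$. If $k\ne h$, let $U$ be the first class of a gallery in $w$ from $h$ to $k$. By Lemma \ref{gate}, $d_U(p,h)\le R+2C$ and $d_U(p,k)>C$. Lemma \ref{ineq} (2) gives $d(p,M_U)\le d(p,k)\le R_1$. So in all cases
\[d(p,h)\le R_2:=R_1+R+3C.\]
Likewise $\pi_{Y_{w'}}(Y_w)$ lies within $R_2$ of a single hyperplane $h'$ of $w'$.

So each $p\in P$ is within $R_2$ of a vertex $y$ in the carrier of $h$ with
\[d(y,h')\le d(Y_w,Y_{w'})+2R_2\le d(h,h')+2R_2.\]
By Lemma \ref{facts} (2), $P$ lies in the $3R_2$-neighbourhood of $\pi_h(h')$. As $h$ and $h'$ are disjoint, $G_h\cap G_{h'}$ preserves their sides. So it preserves $w$, $w'$ and $P$. Bounded holonomy now bounds its number of orbits on $P$.
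\end{proof}

\begin{lem}\label{interosculate}
Two walls cannot contain both a pair of osculating hyperplanes and a pair of crossing hyperplanes, where each pair has one hyperplane from each wall.
\end{lem}

\begin{proof}
Otherwise there are osculating $h,h'$, crossing $k,k'$, and galleries from $h$ to $k$ and from $h'$ to $k'$. Among all such configurations, with arbitrary galleries, choose one of least total length. Let $x$ lie in the carriers of $h$ and $h'$, and let $y$ lie in those of $k$ and $k'$. We may assume the first gallery has positive length and begins with $h,U,gh$, where $g\in\dot K_U$. By Lemma \ref{chain} (1), $d_U(y,gh)\le2C$, so $d_U(x,y)>L-2C$.

\textit{Case 1: $h'\in\OO_U$.} Then $gh$ osculates with $gh'=h'$, which gives a shorter configuration.

\textit{Case 2: $h'\in\I_U$.} If the second gallery begins with $h',U,g'h'$, this defines $g'\in\dot K_U$. Otherwise let $g'=1$. We claim $d_U(y,g'h')\le2C$. This needs proof only when the second gallery begins with a class $V\ne U$. Then $V$ is transverse to $U$. Since $h'$ meets $M_U$, we have $d_V(y,M_U)>0$, and since $h'$ meets $M_V$, Lemma \ref{ineq} (1) gives the claim. So $d_U(gh,g'h')\le4C$. By Lemma \ref{blocks} (2), the pair $(gh,g'h')$ is a translate of $(h,h')$. Again we get a shorter configuration.

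\textit{Case 3: $h'\notin\HH_U$.} Then $\diam_Uh'\le C$, so $h'\ne k'$. Let $V$ be the first class of the second gallery, so that $d_V(x,y)>L-2C$. As $h'\in\I_V\setminus\HH_U$, the classes $U,V$ are transverse. By the previous cases with the roles exchanged, $h\notin\HH_V$. Now $M_V$ meets $h'$, so $\diam_U(\{x\}\cup M_V)\le2C$ and $d_U(y,M_V)>0$. By Lemma \ref{ineq} (1), $\diam_V(\{y\}\cup M_U)\le2C$. Since $M_U$ meets $h$ and $\diam_Vh\le C$, we get $d_V(x,y)\le3C$, a contradiction.
\end{proof}

\section{A geometric model for the quotient}\label{sec_cube}

\subsection{The dual cube complex}
For a wall $w$, let $\bar w$ be the union of its $N$-translates. Since $\bar w$ is $N$-invariant, its parity between $y$ and $ky$ does not depend on $y$ for $k\in N$. This defines a homomorphism $N\to\Z/2$. If $y\in M_U$ and $t\in N_U$, then only members of $\I_U$ separate $y$ from $ty$. So the homomorphism is trivial by Lemma \ref{blocks} (4).

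Hence $\bar w$ partitions $X/N$ into two parts, two vertices being separated when $\bar w$ is odd between them. By \eqref{notouch} and Lemma \ref{full}, $\bar w$ never contains both sides of a hyperplane. So each partition is nontrivial, and the endpoints of each edge are separated by exactly two of the $\bar w$. In particular at most two of the $\bar w$ give the same partition.

Let $\bar X$ be the $CAT(0)$ cube complex dual to this set of partitions \cite{CN}. The group $\bar G$ acts on it, and there is an equivariant map $\iota:X\to X/N\to\bar X$. Each hyperplane of $\bar X$ is \emph{represented} by the walls $w$ which give its partition. Let $\bar d(x,y)$ be the number of $\bar w$ which are odd between $x$ and $y$. Then
\[\tfrac12\bar d(x,y)\le d(\iota x,\iota y)\le\bar d(x,y)\le 2d(x,y).\]

\begin{prop}\label{proper}
$d(x,Ny)\le R\,\bar d(x,y)$ for all $x,y\in X$.
\end{prop}

\begin{proof}
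We may assume $d(x,y)=d(x,Ny)$. Let $\gamma$ be a geodesic from $x$ to $y$. Any two vertices of $\gamma$ form a reduced pair. Suppose $p,q\in\gamma$, $p\in Y_w$ and $q\in kY_w$ with $k\in N$. By Lemma \ref{lift} (2), one $N$-translate of $Y_w$ contains both $p$ and $q$. So $kw=w$ by Lemma \ref{full}. Therefore $\bar d(x,y)$ is the number of walls which are odd between $x$ and $y$.

Call $U$ \emph{long} if $d_U(x,y)>L-4C$. By Lemma \ref{chain} (1), every class in a gallery between two hyperplanes crossing $\gamma$ is long. Call a hyperplane crossing $\gamma$ \emph{free} if it lies in $\I_U$ for no long $U$. A wall with a free hyperplane has no other hyperplane crossing $\gamma$. So free hyperplanes give distinct odd walls.

Let $U$ be long. By Lemma \ref{ineq} (2), $d_U(x,y)=d_U(x,N_Uy)$. This number is at most $R$ and greater than $\kappa$. Lemma \ref{blocks} (5) gives a block $\beta_U$ which is odd between $x$ and $y$ and has no hyperplane within $2C$ of $p_U(x)$ or $p_U(y)$.

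We claim no hyperplane $h$ of $\beta_U$ lies in $\I_V$ for a long $V\ne U$. Such a $V$ would be transverse to $U$, and one of $x,y$ would have positive $d_V$-distance from $M_U$. Since $h$ meets $M_V$, Lemma \ref{ineq} (1) would put that vertex within $d_U$-distance $2C$ of $h$.

Let $w$ be the wall containing $\beta_U$. A gallery in $w$ which starts in $\beta_U$ and uses only long classes cannot leave $\beta_U$. So all members of $w$ whose hyperplanes cross $\gamma$ are in $\beta_U$, and $w$ is odd. By the claim, distinct long classes give distinct walls. None of these walls has a free hyperplane. If there are $f$ free hyperplanes and $l$ long classes, we conclude that
\[d(x,y)\le f+Rl\le R\,\bar d(x,y).\qedhere\]
\end{proof}

\begin{lem}\label{count}\
\begin{enumerate}
\item If $w,w'$ represent crossing hyperplanes of $\bar X$, then $Y_w$ meets $NY_{w'}$.
\item There is $\mu$ with the following property. Let $D\subset X$ be full and let $Z\subset\bar X$ be convex. Suppose each hyperplane crossing $Z$ is represented by a wall $w$ such that $Y_w$ meets $D$. If $A\le G$ preserves $D$ and $Z$ and has $n<\infty$ orbits on $D$, then it has at most $\mu n$ orbits of cubes in $Z$.
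\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose the images of $Y_w$ and $Y_{w'}$ in $X/N$ are disjoint. Then the image of $Y_w$ lies in one part of $\bar w'$, and the image of $Y_{w'}$ lies in one part of $\bar w$. Starting at any vertex, follow a path until it first meets one of the two images. This path crosses neither partition. So the two parts just named cover $X/N$, and the hyperplanes do not cross.

(2) By Lemma \ref{hull}, there is $m$ such that each vertex lies in $Y_w$ for at most $m$ walls $w$. By (1) and Lemma \ref{lift} (3), any finite family of pairwise crossing hyperplanes of $Z$ is represented by walls whose sets $Y_w$ share a vertex of $D$. So $\dim Z\le m$, and there are at most $2^mn$ orbits of such families. A maximal cube of $Z$ is determined by the hyperplanes crossing it, so we can take $\mu=6^m$.
\end{proof}

\begin{prop}\label{step}
$\bar G$ is a uniform lattice in $\aut(\bar X)$, and $\bar X$ is locally finite. Moreover $\bar G$ has bounded holonomy, and $c(\bar G,\bar X)<c(G,X)$.
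\end{prop}

\begin{proof}
The action is proper by Proposition \ref{proper}. It is cocompact by Lemma \ref{count} (2) with $D=X$ and $Z=\bar X$. Hence $\bar X$ is locally finite. Suppose $g\in G$ acts trivially on $\bar X$. Then $gy\in Ny$ for all $y$, by Proposition \ref{proper}. After multiplying by an element of $N$, we may assume $g$ fixes a vertex. Nontrivial elements of $N$ move every vertex more than $2$, so $g$ fixes all neighbours of a fixed vertex, and $g=1$. Thus $\bar G$ acts faithfully.

Choose $\bar r\ge1$ large, and let $\bar h,\bar h'$ be hyperplanes of $\bar X$ with $d(\bar h,\bar h')\ge\bar r$. Represent them by walls $w,w'$ such that $Y_w,Y_{w'}$ is reduced. As $\iota$ is Lipschitz, Lemma \ref{hull} shows that $d(Y_w,Y_{w'})>\max(r,R+C)$ when $\bar r$ is large. Let $A=G_h\cap G_{h'}$ and $P$ be given by Lemma \ref{far}. Then $P$ is full, and $A$ is finite or belongs to $\A_r$.

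A hyperplane crossing $Z=\pi_{\bar h}(\bar h')$ crosses $\bar h$ and $\bar h'$. By Lemma \ref{count} (1) and Lemma \ref{lift} (2), it is represented by a wall $w''$ such that $Y_{w''}$ meets $P$. So $A$ has at most $\mu b'$ orbits on $Z$. Pairs with $d(\bar h,\bar h')<\bar r$ lie in finitely many orbits. This proves bounded holonomy. It also shows that the image of $A$ has finite index in $\bar G_{\bar h}\cap\bar G_{\bar h'}$.

Let $\mathcal B$ be the set of subgroups of $\bar G$ which are finite or commensurate with the image of a member of $\A_r$. We claim $\mathcal B$ is closed under intersection. It suffices to treat the images $\bar A_1,\bar A_2$ of conjugates $A_1,A_2$ of the representatives chosen in Section \ref{sec_choice}. These have full cores $F_1,F_2$. Conjugating $A_2$ by an element of $N$, we may assume the pair $F_1,F_2$ is reduced.

Let $Z_i$ be the convex hull of $\iota(F_i)$. Each hyperplane crossing $Z_i$ is represented by a wall with a hyperplane crossing $F_i$. So $\bar A_i$ is cocompact on $Z_i$ by Lemma \ref{count} (2). By Lemma \ref{lift} (2), that lemma also applies to $D=\pi_{F_1}(F_2)$ and $Z=\pi_{Z_1}(Z_2)$. So the image of $A_1\cap A_2$ is cocompact on $Z$, and it has finite index in $\bar A_1\cap\bar A_2$. This proves the claim.

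Thus $\mathcal B$ contains the family $\A_{\bar r}$ of $(\bar G,\bar X)$. The chosen atom has finite image in $\bar G$, so $c(\bar G,\bar X)\le c_r-1$.
\end{proof}

\subsection{Construction of the special cover}

\begin{prop}\label{pullback}
If $\bar G$ is virtually special, then so is $G$.
\end{prop}

\begin{proof}
The stabilizer of $\bar w$ in $\bar G$ has index at most two in a hyperplane stabilizer, so it is convex. Apply Lemma \ref{pairs} to the pairs $(\bar w,\bar w')$ such that a hyperplane of $w$ touches a hyperplane of $w'$. These form finitely many orbits. Let $G_0\le G$ be the preimage of the resulting subgroup.

Say two halfspaces touch if their hyperplanes do. Suppose $\hs,\hs'$ touch and $g\hs,g'\hs'$ touch, where $g,g'\in G_0$. Let $w,w'$ be the walls containing $g\hs,g'\hs'$. Then there are $a\in G$ and $k\in N$ with $a\hs\in w$ and $a\hs'\in kw'$. So $Y_w$ meets both $Y_{w'}$ and $kY_{w'}$. By Lemma \ref{lift} (1), $k\in G_wG_{w'}$. After changing $a$, we may therefore assume
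\[a\hs\in w\qquad\text{and}\qquad a\hs'\in w'.\]

If $\hs=\hs'$, then $w=w'$, so $g\hs=g'\hs$ by \eqref{notouch}. Thus no element of $G_0$ takes a halfspace to a different one which touches it. An element of $G_0$ preserving a cube therefore fixes its vertices. It also fixes all neighbours of a fixed vertex, so it is trivial. Hence $G_0$ acts freely, and the hyperplanes of $X/G_0$ are embedded, two-sided and do not self-osculate.

If the hyperplanes of $\hs,\hs'$ osculate, then those of $g\hs,g'\hs'$ do not cross, by Lemma \ref{interosculate}. So there is no inter-osculation, and $X/G_0$ is special.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
One direction is Lemma \ref{necessary}. For the other, induct on $c(G,X)$. If $c(G,X)=0$, use Lemma \ref{atom} and Theorem \ref{agol}. Otherwise use Propositions \ref{step} and \ref{pullback}.
\end{proof}

\section{Irreducible products and commensurability}\label{sec_applications}

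\subsection{Factor systems}\label{sec_factor}
Let $F$ be convex and $x\in F$. The \emph{orthogonal complement} $F^\perp$ at $x$ is the set of vertices $z$ such that every hyperplane separating $x$ from $z$ crosses every hyperplane crossing $F$. It is convex, and $F\times F^\perp$ embeds as a convex subcomplex of $X$.

Following \cite{BHS,HS}, $X$ \emph{has a factor system} if the family generated from $X$ and the combinatorial hyperplanes by taking projections is uniformly locally finite. This family consists of the orthogonal complements of finite convex sets \cite{HS}. Any orthogonal complement at $x$ is an intersection of such sets. So there are only finitely many orthogonal complements at each vertex, and this is all we use.

\begin{proof}[Proof of Theorem \ref{factor}]
$(1)\Rightarrow(3)$. Let $G_0\vartriangleleft G$ have finite index $m$ and special quotient. Then $G_0$ embeds in a RAAG so that each $G_0\cap G_h$ is the intersection of $G_0$ with a conjugate of a standard subgroup \cite{HW}. Standard subgroups are retracts. RAAG's have unique roots, being residually torsion free nilpotent \cite{DK}. So standard subgroups are closed under taking roots. If $g^n\in G_h$, then $(g^m)^n\in G_0\cap G_h$, and hence $g^m\in G_h$.

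$(3)\Rightarrow(2)$. Let $H$ act cocompactly on $A\times B$, preserving the factors. The stabilizer $S\le H$ of $A\times\{y\}$ acts cocompactly on $A$, so it is finitely generated. Its image in $\aut(B)$ fixes $y$. So this image is residually finite and has finite orbits on hyperplanes. By (3), the $m$-th power of each element of $S$ fixes $y$ and stabilizes every hyperplane of $B$, so it acts trivially on $B$. A finitely generated residually finite group of finite exponent is finite, by Zelmanov's solution of the restricted Burnside problem \cite{Zel}. So the kernel of $H\to\aut(B)$ is cocompact on $A$. The same holds with the factors exchanged.

$(2)\Rightarrow(1)$. Consider the convex products $P\times P'$ in which $P$ and $P'$ are each other's orthogonal complements at some vertex. The same then holds for the two factors through any vertex of the product. So this family of products is locally finite. It has finitely many orbits, and the stabilizers are cocompact. The subgroup of the stabilizer acting trivially on $P'$ is cocompact on $P$. This follows from (2) if both factors are unbounded, and is clear otherwise. Hence this subgroup has a uniformly bounded number of orbits on $P$.

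Let $d(h,h')>0$ and $x\in P=\pi_h(h')$. Let $I$ be the convex hull of the geodesic used in Lemma \ref{necessary}. Then $P=I^\perp$ at $x$. Put $P'=P^\perp$. Since $I\subset P'$, we have $P=(P')^\perp$, and both $h$ and $h'$ cross $P'$. So the subgroup above lies in $G_h\cap G_{h'}$. Thus $G$ has bounded holonomy, and Theorem \ref{main} applies.
\end{proof}

\subsection{Uniform lattices}

\begin{proof}[Proof of Corollary \ref{lattice}]
The lattice $G_0$ is virtually special, so $X$ has a factor system. Shepherd proved that $G$ has a conjugate commensurate with $G_0$ if and only if all convex subgroups of $G$ are separable \cite[Theorem 1.1 and Section 1.1]{ShComm}. By Theorem \ref{separable}, this holds when $G$ is virtually special. Conversely, a lattice with a conjugate commensurate with $G_0$ is virtually special. Now apply Theorem \ref{factor}.
\end{proof}

\subsection{Groups quasi-isometric to RAAG's}
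Let $\Ga$ and $H$ be as in Theorem \ref{raag}, and let $X(\Ga)$ be the universal cover of the Salvetti complex. A \emph{standard line} in $G(\Ga)$ is a coset of the subgroup generated by one vertex of $\Ga$, and a \emph{standard flat} is a coset of the subgroup generated by a clique. For a parallel class $v$ of standard lines, parallelism identifies all its lines with one set $\Z_v$. We recall the following from \cite{HK} and \cite[Sections 3 and 4]{Huang}.
\begin{enumerate}
\item[(a)] Each quasi-isometry of $G(\Ga)$ is at bounded distance from a unique bijection preserving standard flats. So $H$ acts on $G(\Ga)$ by such bijections, with finite stabilizers and finitely many orbits. It also acts properly and cocompactly on a $CAT(0)$ cube complex $Y$ which contains $G(\Ga)$ equivariantly.
\item[(b)] The hyperplanes of $Y$ are labelled by vertices of $\Ga$, and two edges at a vertex span a square if and only if their labels are adjacent. The labelling need not be $H$-invariant.
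\item[(c)] The hyperplanes of $Y$ are equivariantly partitioned according to the parallel classes $v$. Those belonging to $v$ are dual to the edges of a tree $\beta_v$, which is a line with leaves attached. The stabilizer $H_v$ acts cocompactly on $\beta_v$, and the tips of $\beta_v$ are equivariantly identified with $\Z_v$.
\end{enumerate}
By (b), an orthogonal complement at $x\in Y$ is the set of vertices reached from $x$ using a fixed set of labels. So $Y$ has a factor system.

\begin{proof}[Proof of Theorem \ref{raag}]
Suppose a finite index normal subgroup $H'\le H$ is isomorphic to a finite index subgroup of $G(\Ga)$. Its action on $G(\Ga)$ is quasi-conjugate to the action by left translations. By the uniqueness in (a), the two actions are conjugate by a bijection preserving standard flats. For left translations, the stabilizer of $v$ is closed under roots and acts on $\Z_v$ by translations. Now suppose $g\in H'$ and $g^n$ stabilizes a hyperplane belonging to $v$. Then $g^n$ fixes $v$ and has finite orbits on $\Z_v$. So $g$ fixes $v$ and acts trivially on $\Z_v$, hence on $\beta_v$. Thus Theorem \ref{factor} (3) holds with $m=[H:H']$, and there is no irreducible product.

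Conversely, suppose there is no irreducible product. By Theorem \ref{factor} and Lemma \ref{pairs}, the image of $H$ in $\aut(Y)$ has a finite index subgroup $H'$ which takes no halfspace to a different one touching it. The image of $H'_v$ in $\aut(\beta_v)$ then acts freely and cocompactly, so it is infinite cyclic. Hence we can give each $\Z_v$ a new structure of a simplicial line, in an $H'$-invariant way, such that $H'_v$ acts on it by translations.

Orient these lines arbitrarily. Let each generator $s$ of $G(\Ga)$ act on the right on the set $G(\Ga)$, by moving a point to its new successor on its standard $s$-line. Adjacent generators commute, since the new structures respect parallelism. So this is an action of $G(\Ga)$, and it is transitive. It is also free. Indeed, a reduced word $s_1^{a_1}\cdots s_n^{a_n}$ sends $x$ to $xs_1^{b_1}\cdots s_n^{b_n}$ with all $b_i\ne0$, and the new word is again reduced. Thus the new lines form a copy of the $1$-skeleton of $X(\Ga)$, with the same standard flats, and $H'$ is a uniform lattice in $\aut(X(\Ga))$.

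Let $m$ be given by Theorem \ref{factor} (3) for the action on $Y$. Suppose $g\in H'$ and $g^n$ stabilizes a hyperplane of $X(\Ga)$ dual to a line in the class $v$. Then $g^n$ acts trivially on $\Z_v$, hence on $\beta_v$. So $g^m$ stabilizes every hyperplane of $Y$ belonging to $v$. It therefore fixes $v$, acts trivially on $\Z_v$, and stabilizes the given hyperplane of $X(\Ga)$. By Theorem \ref{factor} and Corollary \ref{lattice}, $H'$ is commensurable to $G(\Ga)$.

So a finite index subgroup of $H$ maps, with finite kernel, onto a finite index subgroup of $G(\Ga)$. RAAG's are good in the sense of Serre \cite{Lor}, so this extension splits over a further finite index subgroup. Hence $H$ is commensurable to $G(\Ga)$.
\end{proof}

\end{document}
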